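# Convergence of smoothed particle hydrodynamics for the compressible Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smoothed particle hydrodynamics is a Lagrangian particle method for gas dynamics that goes back to Lucy (1977) and to Gingold and Monaghan (1977). We prove that its semidiscrete, inviscid form converges to classical periodic solutions of the Euler equations whenever the smoothing length tends to zero and the number of neighbours tends to infinity, with no relation between the two rates. The result covers ideal gases with any adiabatic exponent and variable entropy. It holds for the Gaussian kernel with fixed or adaptive smoothing lengths, and for a class of compactly supported kernels with fixed smoothing length. We give algebraic error bounds and show that convergence fails if the number of neighbours stays bounded.

## 1 Introduction

Smoothed particle hydrodynamics (SPH) was introduced in [10, 11] and has become a standard tool in astrophysics and engineering, see e.g. [13, 15, 16]. Its convergence theory is much less developed. In this paper we study SPH as an approximation of the compressible Euler equations

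$$
D_tv=v\operatorname{div}u,\qquad D_tu=-v\nabla p,\qquad D_ts=0,\qquad p=-\varepsilon_v(v,s)\tag{1.1}
$$

on the torus $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $d\ge2$. Here $v=1/\varrho$ is the specific volume, $u$ the velocity, $s$ the entropy, $\varepsilon$ the specific internal energy, and $D_t=\partial_t+u\cdot\nabla$.

The gas is replaced by $N$ particles of mass $m=1/N$, with positions $X_i(t)$ and constant entropies $S_i$. For a kernel $W$ we write $W_h(z)=h^{-d}W(z/h)$, and we set $z_{ij}=X_i-X_j$. The specific volume $V_i$ and the smoothing length $h_i$ of a particle are determined by

$$
\frac1{V_i}=\sum_jm\,W_{h_i}(z_{ij}),\qquad h_i=h\,V_i^{\beta/d}.\tag{1.2}
$$

With $P_i=-\varepsilon_v(V_i,S_i)$, the particles move according to

$$
\ddot X_i=-\sum_jm\Big[\frac{P_iV_i^2}{\omega_i}\nabla W_{h_i}(z_{ij})+\frac{P_jV_j^2}{\omega_j}\nabla W_{h_j}(z_{ij})\Big].\tag{1.3}
$$

The choice $\beta=0$, $\omega_i=1$ gives the classical method with a fixed smoothing length. The choice $\beta=1$, with the factor $\omega_i$ in (3.2) below, gives the adaptive method of Springel and Hernquist [15]. In both cases $M=Nh^d$ measures the number of neighbours of a particle.

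The question is whether (1.2), (1.3) converges to (1.1) in the joint limit

$$
h\to0,\qquad M\to\infty.\tag{1.4}
$$

Zhu, Hernquist and Li [20] argue from heuristics and experiments that this is the right limit, and they propose $M\sim N^{1/2}$. Convergence also belongs to the first of the grand challenges for SPH listed in [16]. The difficulty is that the truncation error of the force contains a term of size $h^{-1}$ times the irregularity of the particle distribution, see [14]. This term need not be small under (1.4), and the particles need not remain ordered.

We are aware of the following rigorous results. In [6] the smoothing length is kept fixed, and in [4] the limits $N\to\infty$ and $h\to0$ are taken one after the other. Joint limits are treated by Oelschläger [12] and by Franz and Wendland [7, 8], using a modulated energy and a convolution root of the kernel. These works assume a common smoothing length, a neighbour number that grows like a power of $N$, and the pressure law $p\propto\varrho^2$, for which (1.3) reduces to a pair interaction. General barotropic laws are covered in [9], but for a different particle method based on optimal transport.

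Here we prove convergence under (1.4) alone, for general equations of state, variable entropy and adaptive smoothing lengths. We know of no earlier joint-limit theorem for SPH with any one of these features.

Our proof has parallels with the way in which Deckelnick and Nürnberg [2] analysed hyperbolic curvature flow, another second order equation that degenerates along reparameterizations. They adapt the energy law to the error and treat the discrete length element separately from the remaining geometric error. Terms that cannot be estimated are written as total time derivatives and absorbed into the energy. One of them, following Dziuk [5], produces a length defect that equals a weighted sum of squared tangent errors.

For SPH, the internal energy controls the volumes $V_i$ but not the arrangement of the particles. The work done by the truncation error of the force is, up to a harmless term, the time derivative of the *volume defect*

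$$
\mathcal D[\phi]=\int_{\mathbb T^d}\phi\,{\rm d}y-\sum_imV_i\,\phi(X_i)\tag{1.5}
$$

at $\phi=p$. The main new step is to show that this defect dominates a square which controls the arrangement. For $\beta=0$ and $\phi=1$ the inequality is close to Willerton's bound of spread by magnitude [18]. The relevance of positive definite kernels for SPH was pointed out by Dehnen and Aly [3]. We also use the relative energy of Dafermos [1] and a logarithmic Gronwall argument of the kind introduced by Yudovich [19].

Section 2 contains the assumptions on the continuous problem. In Section 3 we derive the properties of the particle system and state the error bound, Theorem 3.5, which is proved in Section 4. Section 5 shows that the condition $M\to\infty$ is necessary.

## 2 Mathematical formulation

Let $\varepsilon:(0,\infty)\times\mathbb R\to(0,\infty)$ be smooth with $\varepsilon_{vv}>0$. For every $s$, we assume that $-\varepsilon_v(\cdot,s)$ maps $(0,\infty)$ onto itself and that $\varepsilon(v,s)\to\infty$ as $v\to0$. For $s,s'$ in any bounded set we require

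$$
v|\varepsilon_v(v,s)|+\varepsilon(v,s')\le C\big(1+\varepsilon(v,s)\big)\qquad\text{for all }v>0.\tag{2.1}
$$

These conditions hold for the ideal gas $\varepsilon=e^sv^{1-\gamma}/(\gamma-1)$ with any $\gamma>1$. We denote by $\bar v(p,s)$ the smooth function defined by $-\varepsilon_v(\bar v,s)=p$.

**Assumption 2.1.** The functions $v,u,s$ belong to $C^2(\mathbb T^d\times[0,T])$ and solve (1.1). Moreover $v>0$, and $\varrho_0=1/v(\cdot,0)$ has integral one.

Let $x(\xi,t)$ be the flow of $u$ with $x(\xi,0)=\xi$, and set $\kappa=v\,\varepsilon_{vv}(v,s)$.

**Lemma 2.2.** *We have*

$$
D_tp=-\kappa\operatorname{div}u,\qquad\frac{\rm d}{{\rm d}t}\int_{\mathbb T^d}p\,{\rm d}y=\int_{\mathbb T^d}(p-\kappa)\operatorname{div}u\,{\rm d}y,\tag{2.2}
$$

*and, for every bounded measurable $\phi$,*

$$
\int_{\mathbb T^d}\phi(x(\xi,t))\,v(x(\xi,t),t)\,\varrho_0(\xi)\,{\rm d}\xi=\int_{\mathbb T^d}\phi\,{\rm d}y.\tag{2.3}
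$$

*Proof.* The first identity is the chain rule, and the second follows on integrating $u\cdot\nabla p$ by parts. Both $\det\nabla x$ and $v(x,t)\varrho_0$ equal one at $t=0$ and have logarithmic time derivative $(\operatorname{div}u)(x,t)$. They therefore agree, and (2.3) is a change of variables. ∎

The quantity (1.5) measures the failure of (2.3) for the particle system.

## 3 Particle discretization

We assume $h\le1/e$ and $M>1$. A sum over $j$ that contains a kernel centred at $X_j$ runs over all periodic images of the particles. All other sums run over the $N$ particles. We write $\|\cdot\|$ for the norm of $L^2(\mathbb T^d)$, set $\widehat W(k)=\int W(z)e^{-2\pi ik\cdot z}\,{\rm d}z$, and abbreviate $\phi_i=\phi(X_i,t)$ for any field $\phi$. Thus $v_i,u_i,s_i,p_i$ are values of the exact solution at the particle. We also put $E_i=\varepsilon(V_i,S_i)$. The constants $c,C>0$ never depend on $N$, $h$ or $t$.

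We consider two cases.

**(G)** $W=G$, where $G(z)=e^{-\pi|z|^2}$, and $\beta\in\{0,1\}$.

**(C)** $\beta=0$, and $W\in C^2_c(\mathbb R^d)$ is radial and radially nonincreasing, has integral one, and satisfies

$$
\widehat W(k)>0,\qquad|k|\,|\nabla\widehat W(k)|\le C\,\widehat W(k).\tag{3.1}
$$

Case (C) contains the normalized $C^2$ Wendland function of dimension $d+2$. For $d=2,3$ this is a multiple of $(1-|z|)_+^5(1+5|z|)$. Indeed, by [17, Theorem 10.35] its radial Fourier transform $F$ in dimension $d+2$ lies between two positive multiples of $(1+r)^{-d-5}$. The radial profile of $\widehat W$ has derivative $-2\pi rF(r)$, and (3.1) follows by integration.

The matrix kernel $Y(z)=-z\otimes\nabla W(z)-W(z)I$ is even, has integral zero and satisfies $|\widehat Y(k)|\le|k||\nabla\widehat W(k)|$. In case (G),

$$
Y_h=\frac{h^2}{2\pi}\nabla^2G_h,\qquad G_a*G_b=G_{\sqrt{a^2+b^2}}.
$$

For vectors $\zeta_1,\dots,\zeta_N$ we define

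$$
\begin{gathered}
\Xi_i=-V_i\sum_jm\,z_{ij}\otimes\nabla W_{h_i}(z_{ij})=I+V_i\sum_jm\,Y_{h_i}(z_{ij}),\qquad\omega_i=1-\beta+\frac\beta d\operatorname{tr}\Xi_i,\\
\operatorname{div}_i\zeta=-\frac{V_i}{\omega_i}\sum_jm\,(\zeta_i-\zeta_j)\cdot\nabla W_{h_i}(z_{ij}).
\end{gathered}\tag{3.2}
$$

Note that $\omega_i>0$. We call a configuration *admissible* if (1.2) has a solution $V_i>0$ for every $i$.

**Lemma 3.1.** *For admissible initial positions, (1.2), (1.3) has a unique global solution. It conserves $\sum_im(\frac12|\dot X_i|^2+E_i)$ and satisfies*

$$
\dot V_i=V_i\operatorname{div}_i\dot X,\qquad\sum_im\,\ddot X_i\cdot\zeta_i=\sum_imP_iV_i\operatorname{div}_i\zeta\quad\text{for all }\zeta.\tag{3.3}
$$

*Proof.* If $\beta=0$, every configuration is admissible and the force is a $C^1$ function on a compact space. If $\beta=1$, then (1.2) reads

$$
\sum_jG(z_{ij}/h_i)=M.\tag{3.4}
$$

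The left-hand side has positive derivative with respect to $h_i$, and increases from the number of particles located at $X_i$ to infinity. Hence the admissible set is open, and on it $h_i$ is unique and smooth.

Differentiating (1.2) and using $h\partial_hW_h=-dW_h-z\cdot\nabla W_h$ gives the first identity in (3.3). The second follows from (1.3) by exchanging $i$ and $j$. Together they imply conservation of energy.

For $\beta=1$ and fixed $N$, the energy bound gives $h_i\ge h_{\min}>0$. The solution then stays in the compact set on which $\sum_jG(z_{ij}/h_{\min})\le M$ for all $i$. This set consists of admissible configurations, so the solution is global. ∎

We now turn to the discrete counterpart of (2.3). Let $\chi$ be a Lipschitz function on $\mathbb T^d$. In case (G) we set

$$
K_j=G_{h_j/\sqrt2}(\cdot-X_j),\qquad f_\chi=\sum_jmV_j\chi_jK_j,\qquad\mathcal N[\chi]=\|f_\chi-\chi\|^2.
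$$

In case (C) we set $\sigma=\sum_imV_i\delta_{X_i}$, $\nu=\sigma-{\rm d}y$ and $\mathcal N[\chi]=\|\chi\nu\|_W^2$, where for a signed measure $\mu$

$$
\|\mu\|_W^2=\int_{\mathbb T^d}W_h*\mu\,{\rm d}\mu=\sum_{k\in\mathbb Z^d}\widehat W(hk)\,|\hat\mu(k)|^2.
$$

Finally, let $r_i=h_i+\beta M^{-1}\sum_j|z_{ij}|\,G(z_{ij}/h_i)$.

**Lemma 3.2.** *For every admissible configuration and every Lipschitz function $\chi\ge0$,*

$$
\mathcal N[\chi]\le\mathcal D[\chi^2]+C\|\chi\|_\infty\|\nabla\chi\|_\infty\sum_imV_ir_i.\tag{3.5}
$$

*In particular,*

$$
\sum_imV_i\le1-\mathcal N[1]\le1.\tag{3.6}
$$

*Proof.* Let $h_{ij}^2=\frac12(h_i^2+h_j^2)$ and $R=\|\chi\|_\infty\|\nabla\chi\|_\infty\sum_imV_ir_i$. We expand the square in $\mathcal N[\chi]$. Convolution with $G_{h_i/\sqrt2}$, respectively $W_h$, changes $\chi$ by at most $Ch_i\|\nabla\chi\|_\infty$. Moreover $\int\chi\,W_h*\chi\le\int\chi^2$. In both cases we obtain

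$$
\mathcal N[\chi]\le\sum_{i,j}m^2V_iV_j\chi_i\chi_jW_{h_{ij}}(z_{ij})-2\sum_imV_i\chi_i^2+\int_{\mathbb T^d}\chi^2\,{\rm d}y+CR.
$$

It remains to bound the double sum by $\sum_imV_i\chi_i^2+R$. For $\beta=0$ this follows from $V_iV_j\chi_i\chi_j\le\frac12(V_i^2\chi_i^2+V_j^2\chi_j^2)$ and (1.2).

For $\beta=1$ we claim that

$$
V_iV_jG_{h_{ij}}(z)\le\tfrac12\big(V_i^2G_{h_i}(z)+V_j^2G_{h_j}(z)\big).\tag{3.7}
$$

Write $a=h_i$, $b=h_j$ and $q=\pi|z|^2$. Since $V_i=(h_i/h)^d$, the claim reads

$$
(ab/h_{ij})^de^{-q/h_{ij}^2}\le\tfrac12\big(a^de^{-q/a^2}+b^de^{-q/b^2}\big).
$$

By Jensen's inequality the right-hand side is at least

$$
\tfrac12(a^d+b^d)\exp\Big(-q\,\frac{a^{d-2}+b^{d-2}}{a^d+b^d}\Big).
$$

The fraction is at most $h_{ij}^{-2}$, because $(a^2-b^2)(a^{d-2}-b^{d-2})\ge0$ for $d\ge2$. In addition $(ab/h_{ij})^d\le(ab)^{d/2}\le\frac12(a^d+b^d)$. This proves (3.7).

By (3.7) and symmetry, the double sum is at most

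$$
\sum_imV_i\chi_i\,\frac1M\sum_j\chi_jG(z_{ij}/h_i).
$$

The bound follows from $\chi_j\le\chi_i+\|\nabla\chi\|_\infty|z_{ij}|$ and (3.4). ∎

**Remark 3.3.** By (3.3),

$$
\sum_imV_i\big(p_i\operatorname{div}_i\dot X+(\nabla p)_i\cdot\dot X_i\big)=\mathcal D[p_t]-\frac{\rm d}{{\rm d}t}\mathcal D[p].
$$

The left-hand side is the truncation error of the pressure force, tested with the particle velocities. We never estimate it. Instead we add $\mathcal D[p]$ to the error energy, where Lemma 3.2 gives it the right sign.

For the initial data, let $\Omega_1,\dots,\Omega_N$ be a measurable partition of $\mathbb T^d$. For a fixed $C_0$ we assume

$$
\int_{\Omega_i}\varrho_0\,{\rm d}\xi=m,\qquad\sup_{\xi\in\Omega_i}|X_i(0)-\xi|\le C_0N^{-1/d},\qquad\dot X_i(0)=u_i(0),\qquad S_i=s_i(0).\tag{3.8}
$$

No lattice structure is required. We put

$$
\epsilon_h=h|\log h|^\beta,\qquad\eta=\epsilon_h+M^{-1/d}.
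$$

**Lemma 3.4.** *If $\eta$ is small enough, the initial configuration is admissible and $|V_i(0)-v_i(0)|\le C\eta$ for all $i$.*

*Proof.* Let $\lambda$ range over a compact subset of $(0,\infty)$. The function $z\mapsto\sup_{|z'-z|\le C_0h}|\nabla W_{\lambda h}(z')|$ has integral at most $C/h$. Since $N^{-1/d}=hM^{-1/d}$, (3.8) gives

$$
\sum_jmW_{\lambda h}(z_{ij})=(W_{\lambda h}*\varrho_0)(X_i)+O(M^{-1/d})=1/v_i+O(\eta).
$$

For $\beta=0$ take $\lambda=1$. For $\beta=1$, equation (1.2) says that the increasing function $\lambda^d\sum_jmG_{\lambda h}(z_{ij})=\lambda^d/v_i+O(\eta)$ equals one at $\lambda^d=V_i$. The intermediate value theorem gives the claim. ∎

We measure the error in position, velocity, density and pressure by

$$
\operatorname{err}(t)=\sum_i\int_{\Omega_i}\big(|X_i-x|^2+|\dot X_i-x_t|^2\big)\varrho_0\,{\rm d}\xi+\Big(\sum_imV_i\big(|V_i^{-1}-\varrho_i|+|P_i-p_i|\big)\Big)^2.
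$$

Here $X_i(t)-x(\xi,t)$ is lifted to $\mathbb R^d$ continuously in time, starting from the short vector in (3.8). Our main result is the following.

**Theorem 3.5.** *Let Assumption 2.1 and (3.8) hold. There are constants $\eta_0,C,C_*>0$, depending only on the solution, $\varepsilon$, $W$ and $C_0$, such that for $\eta\le\eta_0$ the system (1.2), (1.3) has a unique solution and, for $0\le t\le T$,*

$$
\operatorname{err}(t)\le C\eta^{\exp(-C_*t)}\quad\text{in case (G)},\qquad\operatorname{err}(t)\le C\eta\quad\text{in case (C)}.
$$

*In particular, $\max_{[0,T]}\operatorname{err}\to0$ in the limit (1.4).*

## 4 Proof of Theorem 3.5

Existence and uniqueness follow from Lemmas 3.1 and 3.4. We abbreviate

$$
e_i=\dot X_i-u_i,\qquad\bar v_i=\bar v(p_i,S_i),\qquad H_i=E_i-\varepsilon(\bar v_i,S_i)+p_i(V_i-\bar v_i),
$$

$$
\mathcal K=\tfrac12\sum_im|e_i|^2,\qquad\mathcal H=\sum_imH_i,\qquad\psi=\sum_i\int_{\Omega_i}|X_i-x|^2\varrho_0\,{\rm d}\xi.
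$$

Since $u$ is Lipschitz,

$$
\psi'\le C(\psi+\mathcal K).\tag{4.1}
$$

The entropy $s$ is Lipschitz and constant along the flow, and $v_i=\bar v(p_i,s_i)$. Hence (3.8) implies

$$
\sum_im\big(|S_i-s_i|^2+|\bar v_i-v_i|^2\big)\le C(\psi+h^2).\tag{4.2}
$$

Fix $0<v_-<v_+$ such that $[2v_-,v_+/2]$ contains $\bar v(p',s')$ for all $p'$ in the range of $p$ and all $s'$ in the range of $s$. At a given time, let $\mathcal G$ be the set of particles with $V_i\in[v_-,v_+]$, and let $\mathcal B$ be its complement.

As a function of $V_i$, the quantity $H_i$ is strictly convex and has a double zero at $\bar v_i$. Thus $H_i\ge c|V_i-\bar v_i|^2$ on $\mathcal G$ and $H_i\ge c(1+V_i)$ on $\mathcal B$. As also $E_i\le H_i+C$, we obtain

$$
\sum_{i\in\mathcal G}m|V_i-\bar v_i|^2+\sum_{i\in\mathcal B}m(1+V_i+E_i)\le C\mathcal H.\tag{4.3}
$$

We begin with two a priori bounds.

**Lemma 4.1.** *For every $\lambda>0$, every $y$ and every admissible configuration,*

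$$
\sum_{j\in\mathcal G}m\,G_{\lambda h}(y-X_j)\le C_\lambda,\qquad\text{and, if }\beta=0,\qquad\sum_jmV_j\,G_{\lambda h}(y-X_j)\le C_\lambda.
$$

*Proof.* Tile $\mathbb R^d$ by cubes of side $ch$, with $c$ small. Suppose that a cube contains $n$ particles, one of which is $j$. If $j\in\mathcal G$ or $\beta=0$, then $h_j$ is comparable to $h$, and (1.2) gives $1/V_j\ge c'nmh^{-d}$. The sum of $mV_j$ over all such $j$ in the cube is therefore at most $Ch^d$. Summing over the cubes proves both bounds. ∎

**Lemma 4.2.** *For every $\delta>0$ there are $C_\delta,h_\delta>0$ such that, for $h\le h_\delta$,*

$$
\sum_imV_ir_i\le\delta\mathcal H+C_\delta(\psi+\epsilon_h).
$$

*Proof.* If $\beta=0$, then $r_i=h$ and (3.6) suffices. Let $\beta=1$. If at least $hN$ particles lie within distance $\theta$ of $X_i$, then (3.4) gives $h^d\ge h\,e^{-\pi\theta^2/h_i^2}$, and so

$$
h_i^2|\log h|\le\pi\theta^2.\tag{4.4}
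$$

This always applies with $\theta=\sqrt d$. In particular $h_i\le C$. Jensen's inequality with the weights $G(z_{ij}/h_i)/M$ now yields

$$
\exp\frac{\pi(r_i-h_i)^2}{2h_i^2}\le\frac1M\sum_jG(z_{ij}/h_i)^{1/2}\le\frac{CN}M=Ch^{-d}.
$$

Hence $r_i\le Ch_i|\log h|^{1/2}$. It follows that $r_i\le C$ for all $i$, and that $r_i\le C\epsilon_h$ if $V_i\le v_+$.

Fix $\theta\in(0,1)$. By (2.3), the labels $\xi$ for which $x(\xi,t)$ lies within $\theta/2$ of $X_i$ have mass at least $c\theta^d$. The labels for which $x(\xi,t)$ is further than $\theta/2$ from its own particle have mass at most $4\psi/\theta^2$.

If $\psi\le c\theta^{d+2}/8$ and $h\le c\theta^d/2$, it follows that (4.4) holds for every $i$. Then $r_i\le C\theta$, and (4.3) gives $\sum_imV_ir_i\le C\epsilon_h+C\theta\mathcal H$. If instead $\psi>c\theta^{d+2}/8$, then $\sum_imV_ir_i\le C\le C_\theta\psi$ by (3.6). It remains to choose $\theta$ with $C\theta\le\delta$. ∎

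We define the error energy

$$
\mathcal E=\mathcal K+\mathcal H+\mathcal D[p]+C_1(\psi+\epsilon_h).
$$

By Lemma 3.2 with $\chi=\sqrt p$ and Lemma 4.2, we can fix $C_1$ such that, for small $h$,

$$
\mathcal E\ge\mathcal K+\tfrac12\mathcal H+\psi+\epsilon_h.\tag{4.5}
$$

In particular $\sum_imV_ir_i\le C\mathcal E$. By definition we also have $\mathcal D[p]\le\mathcal E$. Given a Lipschitz function $\phi$, choose a constant $\Lambda>0$ with $\Lambda p\pm\phi\ge1$. Lemma 3.2 gives $\mathcal D[\Lambda p\pm\phi]\ge-C\mathcal E$. Consequently, for Lipschitz functions $\phi$ and $\chi\ge0$,

$$
|\mathcal D[\phi]|\le C\mathcal E,\qquad\mathcal N[\chi]\le C\mathcal E,\tag{4.6}
$$

with constants that depend on their $W^{1,\infty}$ norms.

Next we derive the error equation. From (1.1) and (2.2) we have

$$
\dot u_i=-v_i(\nabla p)_i+(\nabla u)_ie_i,\qquad\dot p_i=-\kappa_i(\operatorname{div}u)_i+(\nabla p)_i\cdot e_i.
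$$

The derivative of $H_i$ with respect to $\bar v_i$ vanishes, so $\dot H_i=(p_i-P_i)\dot V_i+(V_i-\bar v_i)\dot p_i$. Choosing $\zeta=e$ in (3.3), we find

$$
(\mathcal K+\mathcal H)'=\frac{\rm d}{{\rm d}t}\sum_imV_ip_i-\sum_imP_iV_i\operatorname{div}_iu-\sum_im\bar v_i\dot p_i-\sum_im\,e_i\cdot\dot u_i.
$$

We move the total derivative to the left and add the second identity in (2.2). This gives

$$
(\mathcal K+\mathcal H+\mathcal D[p])'=R^1+R^2+R^3+R^4,\tag{4.7}
$$

where

$$
\begin{aligned}
R^1&=\sum_im\,e_i\cdot\big((v_i-\bar v_i)(\nabla p)_i-(\nabla u)_ie_i\big),\\
R^2&=\mathcal D[(p-\kappa)\operatorname{div}u],\\
R^3&=-\sum_im(\operatorname{div}u)_i\big[(P_i-p_i)V_i+\kappa_i(V_i-\bar v_i)\big],\\
R^4&=-\sum_imP_iV_i\big(\operatorname{div}_iu-(\operatorname{div}u)_i\big).
\end{aligned}
$$

The first two terms are bounded by $C\mathcal E$ in view of (4.2), (4.5) and (4.6). For $i\in\mathcal G$, the bracket in $R^3$ equals

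$$
\big(\kappa_i-V_i\varepsilon_{vv}(\bar v_i,S_i)\big)(V_i-\bar v_i)+O(|V_i-\bar v_i|^2)=O\big(|V_i-\bar v_i|^2+|S_i-s_i|^2\big).
$$

For $i\in\mathcal B$ it is $O(1+V_i+E_i)$ by (2.1). Hence

$$
|R^1|+|R^2|+|R^3|\le C\mathcal E.\tag{4.8}
$$

The last term depends on the arrangement of the particles, and it is here that we need the bound on $\mathcal N$.

**Lemma 4.3.** *We have $|R^4|\le CL\mathcal E$, where $L=\log(e+1/\mathcal E)$ in case (G) and $L=1$ in case (C).*

*Proof.* Let $\Gamma=G_{\lambda h}$ with $\lambda=2\max\{1,v_+\}$. The kernels attached to particles in $\mathcal G$, and to all particles if $\beta=0$, have width between $ch$ and $\lambda h/2$. They are bounded by $C\Gamma$, and so are their scaled derivatives and their products with powers of $|z|/h$. We use this and Lemma 4.1 throughout.

Since $|V_i-V_j|\le|V_i-v_i|+|V_j-v_j|+C|z_{ij}|$, the bounds (4.2), (4.3) and (4.5) give

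$$
\sum_{i\in\mathcal G}m|V_i-v_i|^2+\sum_{i,j\in\mathcal G}m^2|V_i-V_j|^2\,\Gamma(z_{ij})\le C\mathcal E.\tag{4.9}
$$

*Step 1: particles in $\mathcal B$.* As $W$ is radially nonincreasing, $|\operatorname{div}_iu|\le C\operatorname{tr}\Xi_i/\omega_i$. If $\beta=1$ this is bounded, so the contribution of $\mathcal B$ to $R^4$ is $O(\mathcal H)$ by (2.1) and (4.3).

If $\beta=0$, we must also bound $\sum_{i\in\mathcal B}\sum_jm^2(1+E_i)V_i\Gamma(z_{ij})$. When $V_i>V_j$, the monotonicity of $\varepsilon$ and (2.1) give $E_i\le C(1+E_j)$. Moreover $1+E_j\le CV_j$ for $j\in\mathcal G$. Thus for all $i,j$

$$
(1+E_i)V_i\le C(1+V_i+E_i)V_j+C\,\mathbf 1_{j\in\mathcal B}(1+E_j)V_i.
$$

We sum the first term over $j$ and the second over $i$, using the second bound of Lemma 4.1. The result is again $O(\mathcal H)$.

*Step 2: linearization on $\mathcal G$.* For $i\in\mathcal G$ set

$$
\Theta_i=V_i\sum_{j\in\mathcal G}mY_{h_i}(z_{ij}),\qquad\tau_i=\sum_{j\in\mathcal B}m\Gamma(z_{ij}).
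$$

Then $|\Theta_i|\le C$, $\Xi_i=I+\Theta_i+O(\tau_i)$ and $\sum_{i\in\mathcal G}m\tau_i\le C\mathcal H$. The Taylor remainder $u_i-u_j-(\nabla u)_iz_{ij}$ is $O(\min\{|z_{ij}|,|z_{ij}|^2\})$, and therefore

$$
\omega_i\operatorname{div}_iu=(\operatorname{div}u)_i+(\nabla u)_i:\Theta_i+O(\tau_i+h).
$$

With $a=\nabla u-\frac\beta d(\operatorname{div}u)I$ we deduce

$$
\operatorname{div}_iu-(\operatorname{div}u)_i=a_i:\Theta_i+O(|\Theta_i|^2+\tau_i+h).
$$

This is immediate for $\beta=0$. For $\beta=1$ it follows by expanding $1/\omega_i$ when $|\Theta_i|+\tau_i$ is below a small constant. Otherwise it holds because $\operatorname{div}_iu$ and $\Theta_i$ are bounded.

On $\mathcal G$ we have $|P_i-p_i|\le C|V_i-\bar v_i|$. In terms of the Lipschitz matrix field $A=pa$, it therefore suffices to prove

$$
\sum_{i\in\mathcal G}m|\Theta_i|^2\le C\mathcal E,\qquad|\Sigma|\le CL\mathcal E,\quad\text{where }\ \Sigma=\sum_{i,j\in\mathcal G}m^2V_i^2A_i:Y_{h_i}(z_{ij}).\tag{4.10}
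$$

Replacing $A_i$ by $A_{ij}=\frac12(A_i+A_j)$ changes $\Sigma$ by $O(h)$. Since $Y$ is even,

$$
\Sigma=\sum_{i,j\in\mathcal G}m^2A_{ij}:\tfrac12\big(V_i^2Y_{h_i}+V_j^2Y_{h_j}\big)(z_{ij})+O(h).\tag{4.11}
$$

*Step 3: proof of (4.10) in case (G).* Let $f=\sum_{j\in\mathcal G}mV_jK_j$, and let $f_1$ be the function $f_\chi$ for $\chi=1$. Then $0\le f\le C$ and $f\le f_1$. Distinguishing whether or not $f_1-f\le1$, we see that $|f-1|^2\le C(|f_1-1|^2+f_1-f)$. Hence

$$
\|f-1\|^2\le C\Big(\mathcal N[1]+\sum_{i\in\mathcal B}mV_i\Big)\le C\mathcal E.\tag{4.12}
$$

For $i\in\mathcal G$ we have

$$
\frac{h_i^2}{2\pi}\big(\nabla^2G_{h_i/\sqrt2}*(f-1)\big)(X_i)=\sum_{j\in\mathcal G}mV_j\frac{h_i^2}{2\pi}\nabla^2G_{h_{ij}}(z_{ij}).
$$

Each summand agrees with the corresponding summand of $\Theta_i$ when $V_j=V_i$. It follows that

$$
|\Theta_i|\le C(\Gamma*|f-1|)(X_i)+C\sum_{j\in\mathcal G}m|V_i-V_j|\Gamma(z_{ij}).
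$$

The Cauchy–Schwarz inequality, (4.9) and (4.12) give the first bound in (4.10).

For the second bound, consider

$$
\tfrac12\big(V_i^2Y_{h_i}+V_j^2Y_{h_j}\big)(z)-\frac1{2\pi}V_iV_jh_ih_j\nabla^2G_{h_{ij}}(z)
$$

as a function of $(V_i,V_j)\in[v_-,v_+]^2$. It is symmetric and vanishes on the diagonal, so its gradient vanishes there as well. Its second derivatives are $O(\Gamma(z))$. It is therefore $O(|V_i-V_j|^2\Gamma(z))$, and by (4.9) it contributes $O(\mathcal E)$ to (4.11).

We now insert $\nabla^2G_{h_{ij}}(z_{ij})=-\int_{\mathbb R^d}\nabla K_i\otimes\nabla K_j\,{\rm d}y$ and replace $A_{ij}$ by $A(y)$ under the integral. As $|A_{ij}-A(y)|\le C(|y-X_i|+|y-X_j|)$, this costs $O(h)$. We arrive at

$$
\Sigma=-\frac1{2\pi}\int_{\mathbb T^d}A:g\otimes g\,{\rm d}y+O(\mathcal E),\qquad g=\sum_{j\in\mathcal G}mV_jh_j\nabla K_j.
$$

Furthermore,

$$
|g-hv^{\beta/d}\nabla f|(y)\le C\sum_{j\in\mathcal G}m\big(|V_j-v_j|+h\big)\Gamma(y-X_j),
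$$

so that $|\Sigma|\le Ch^2\|\nabla f\|^2+C\mathcal E$ by (4.9).

Choose $c>0$ with $ch\le h_j/2$ for all $j\in\mathcal G$. Then $f=G_{ch}*f_0$, where $f_0$ is defined like $f$ but with the widths $(h_j^2/2-c^2h^2)^{1/2}$. Lemma 4.1 gives $0\le f_0\le C$. Splitting the Fourier series at $|hk|^2=\Lambda$, we obtain

$$
h^2\|\nabla f\|^2\le C\Lambda\|f-1\|^2+C\|f_0\|^2\sup_{q\ge\Lambda}qe^{-2\pi c^2q}\le C\Lambda\mathcal E+Ce^{-\pi c^2\Lambda}.
$$

We take $\Lambda=L/(\pi c^2)$. Since $e^{-L}\le\mathcal E$, this proves (4.10).

*Step 4: proof of (4.10) in case (C).* By (3.1) we have $|\widehat Y|\le C\widehat W$. Thus, for signed measures $\mu_1,\mu_2$,

$$
\Big|\int_{\mathbb T^d}Y_h*\mu_1\,{\rm d}\mu_2\Big|\le C\|\mu_1\|_W\|\mu_2\|_W.\tag{4.13}
$$

Lemma 4.1 gives $\|\sum_{i\in\mathcal G}mc_i\delta_{X_i}\|_W^2\le C\sum_{i\in\mathcal G}mc_i^2$ for all real $c_i$. By (4.13), duality and (4.6),

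$$
\sum_{i\in\mathcal G}m|(Y_h*\nu)(X_i)|^2\le C\|\nu\|_W^2\le C\mathcal E.
$$

Since $Y_h*\nu=Y_h*\sigma$, we also have

$$
|\Theta_i-(Y_h*\nu)(X_i)|\le C\sum_{j\in\mathcal G}m|V_i-V_j|\Gamma(z_{ij})+C\sum_{j\in\mathcal B}mV_j\Gamma(z_{ij}).
$$

The last sum is bounded uniformly in $i$, and its sum over $i\in\mathcal G$ with weight $m$ is $O(\mathcal H)$. Together with (4.9) this proves the first bound in (4.10).

In (4.11) we may replace $\frac12(V_i^2+V_j^2)$ by $V_iV_j$ at the cost $O(\mathcal E)$, by (4.9). Adding the pairs with an index in $\mathcal B$ then costs $O(\mathcal H)$. Hence

$$
\Sigma=\int_{\mathbb T^d}A:(Y_h*\nu)\,{\rm d}\nu+\int_{\mathbb T^d}A:(Y_h*\nu)\,{\rm d}y+O(\mathcal E).
$$

Each entry of $A$ is a difference of nonnegative Lipschitz functions, so the first integral is $O(\mathcal E)$ by (4.13) and (4.6). In the second we move the convolution onto $A$. It is then $O(h)$, because $\int Y=0$ and $|\nu|(\mathbb T^d)\le2$. This proves (4.10) and the lemma. ∎

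Combining (4.1), (4.7), (4.8) and Lemma 4.3, we obtain

$$
\mathcal E'\le C_*L\mathcal E\qquad\text{on }[0,T].
$$

At $t=0$ we have $\mathcal K=0$, $\psi\le Ch^2$ and $\bar v_i=v_i$. Lemma 3.4 gives $\mathcal H\le C\eta^2$, and together with (3.8) it gives $|\mathcal D[p]|\le C\eta$. Thus $\mathcal E(0)\le C\eta$.

In case (C), Gronwall's lemma yields $\mathcal E\le C\eta$ on $[0,T]$. In case (G),

$$
L'=-\frac{\mathcal E'}{\mathcal E(1+e\mathcal E)}\ge-C_*L,
$$

and so $e+1/\mathcal E(t)\ge\mathcal E(0)^{-\exp(-C_*t)}$. For small $\eta_0$ the right-hand side exceeds $2e$ on $[0,T]$. Hence $\mathcal E(t)\le2\,\mathcal E(0)^{\exp(-C_*t)}$.

Finally, $|\dot X_i-x_t|\le|e_i|+C|X_i-x|$ and $V_i|V_i^{-1}-\varrho_i|=\varrho_i|V_i-v_i|$. Treating $\mathcal G$ and $\mathcal B$ separately and using (2.1), (4.2), (4.3) and (4.5), we find $\operatorname{err}\le C(\mathcal E+\mathcal E^2)$. This completes the proof. ∎

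## 5 Bounded neighbour numbers

Lemma 3.2 also shows that the condition $M\to\infty$ cannot be dropped, for any solution of (1.1).

**Theorem 5.1.** *Let Assumption 2.1 hold. In case (G) or (C), consider solutions of (1.2), (1.3), (3.8) along a sequence with $h\to0$ and $M$ bounded. Then $\liminf\operatorname{err}(t)>0$ for every $t\in[0,T]$.*

*Proof.* Suppose that $\operatorname{err}(t)\to0$ and $M\to M_*$ along a subsequence. Then $\sum_im|V_i-v_i|\to0$. By (2.3) and the convergence of the positions, $\sum_imV_i\to1$. Since $V_i\le2|V_i-v_i|$ on $\mathcal B$, we also have $\sum_{i\in\mathcal B}mV_i\to0$.

By (3.6), $\mathcal N[1]\to0$. Let $F=G_{1/\sqrt2}$ in case (G) and $F=W$ in case (C). In the latter case $\|W_h*\nu\|^2\le\mathcal N[1]$, as $\widehat W\le1$. In both cases it follows that

$$
f=\sum_{j\in\mathcal G}mV_jF_{h_j}(\cdot-X_j)\to1\qquad\text{in }L^1(\mathbb T^d).
$$

The nonnegative function $G_h*|f-1|+\sum_jm|V_j-v_j|\,G_h(\cdot-X_j)$ therefore has integral tending to zero. Choose points $y_h$ at which its value tends to zero, and set $y_j=(X_j-y_h)/h$. Then $f(y_h+h\,\cdot)\to1$ in $L^1_{\rm loc}(\mathbb R^d)$. Because $mG_h(y_h-X_j)=M^{-1}G(y_j)$ and $M$ is bounded, also $V_j-v(y_h,t)\to0$, uniformly for $y_j$ in bounded sets.

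By Lemma 4.1, each unit cube contains at most $CM$ of the points $y_j$ with $j\in\mathcal G$. Along a further subsequence, their counting measures converge vaguely to a purely atomic measure $\mu$ with uniformly bounded mass on unit cubes, and $v(y_h,t)\to v_*>0$. Passing to the limit in $f(y_h+h\,\cdot)$ gives

$$
F_\lambda*\big(M_*^{-1}v_*\,\mu-{\rm d}y\big)=0,\qquad\lambda=v_*^{\beta/d}.
$$

The Fourier transform of $F_\lambda$ is smooth and has no zeros. Hence $M_*^{-1}v_*\mu={\rm d}y$ as tempered distributions, which is impossible for a purely atomic measure. ∎

Theorems 3.5 and 5.1 show that, for the kernels considered here and as $h\to0$, SPH converges if and only if the neighbour number tends to infinity.

We do not claim that the rates in Theorem 3.5 are sharp. The analysis does not cover time stepping, artificial viscosity, boundaries or shocks. It also leaves open compactly supported kernels that violate (3.1), such as the cubic spline, and compactly supported kernels with adaptive smoothing lengths, for which a substitute for (3.7) would be needed.
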